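# Macdonald positivity in superspace via Schubert polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Macdonald positivity conjecture in superspace of Blondeau-Fournier, Desrosiers, Lapointe and Mathieu, and Lapointe's positivity conjecture for $m$-symmetric Macdonald polynomials. Both follow from one theorem: after the substitution $x_{i-N}=qx_i$, every back stable Schubert polynomial expands positively in suitably normalized nonsymmetric Macdonald polynomials.

## 1. Introduction

### 1.1. The two conjectures

We use the superspace notation of Jones and Lapointe [JL]. Thus $P_\Lambda$ is the Macdonald polynomial in superspace indexed by a superpartition $\Lambda=(\Lambda^a;\Lambda^s)$, and $s_\Lambda=P_\Lambda|_{q=t=0}$. Let $\mathcal B\Lambda$ be the set of squares of $\Lambda$ that do not have both a circle in their row and a circle in their column. The integral form is
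$$J_\Lambda=\prod_{s\in\mathcal B\Lambda}\bigl(1-q^{a_{\Lambda^\circledast}(s)}t^{l_{\Lambda^*}(s)+1}\bigr)\,P_\Lambda .$$
Let $\varphi$ be the algebra map with $\varphi(p_k)=(1-t^k)p_k$ and $\varphi(\tilde p_k)=\tilde p_k$.

**Theorem A.** *The coefficients in $J_\Lambda=\sum_\Omega K_{\Omega\Lambda}(q,t)\,\varphi(s_\Omega)$ lie in $\mathbb N[q,t]$.*

This was conjectured in [BDLM1, BDLM2] and motivates the study of $s_\Lambda$ in [JL]. It was known in fermionic degree $m=0$, by Haiman [H], and for $m\ge|\Lambda|-\binom m2$, by [BLM].

Lapointe [La] later stated a companion conjecture for functions symmetric in all but their first $m$ variables. Its terms are defined in §7.

**Theorem B.** *For the $m$-symmetric Macdonald polynomials, the coefficients in $J_\Lambda[X/(1-t)]=\sum_\Omega K_{\Omega\Lambda}(q,t)\,s_\Omega(x;t)$ lie in $\mathbb N[q,t]$.*

For general $m$, the best previous result is the case $t=1$, due to Lapointe and Pena [LP].

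Two other nonsymmetric positivity conjectures have been proposed. The atom positivity conjecture of [BHMPS] was disproved by Alexandersson [A]. Knop's conjecture [Kn] is not addressed here.

### 1.2. Schubert positivity

Let $E_\eta$, $\eta\in\mathbb N^N$, be the nonsymmetric Macdonald polynomials and $T_u$, $u\in S_N$, the Hecke operators (see §2). Write $[E_\eta]f$ for the coefficient of $E_\eta$ in $f$. Put
$$d_\eta=\prod_{i=1}^N\prod_{j=1}^{\eta_i}\bigl(1-q^{\eta_i-j+1}t^{l(i,j)}\bigr),$$
$$l(i,j)=\#\{k>i: j\le\eta_k\le\eta_i\}+\#\{k<i: j-1\le\eta_k<\eta_i\}.$$

Let $w$ be a finitely supported permutation of $\mathbb Z$, of length $n$. Its back stable Schubert polynomial [LLS] is $\mathfrak S_w=\sum x_{i_1}\cdots x_{i_n}$. The sum is over reduced words $a_1\cdots a_n$ of $w$ and integers $i_1\le\dots\le i_n$ such that $i_k\le a_k$, and $i_k<i_{k+1}$ whenever $a_k<a_{k+1}$. The substitution
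$$x_{i-N}=qx_i\qquad(i\in\mathbb Z)\tag{1}$$
turns $\mathfrak S_w$ into a polynomial $\mathfrak S_w^q\in\mathbb Q(q)[x_1,\dots,x_N]$.

Cut $[1,N]$ into consecutive *blocks* of sizes $\mathbf m=(m_1,\dots,m_r)$. Put $N_j=m_1+\dots+m_j$, extended to $j\in\mathbb Z$ by $N_{j+r}=N_j+N$. Write $i\lessdot k$ if $i<k$ lie in the same block, and set
$$\Delta=\prod_{i\lessdot k}(tx_i-x_k),\qquad \delta=(m_1-1,\dots,1,0,\ \dots,\ m_r-1,\dots,1,0).$$
Call $\eta$ *strict* if it is strictly decreasing on each block. For strict $\eta$, let $d^{\mathbf m}_\eta$ be $d_\eta$ without the factors of the cells $(i,\eta_k+1)$, $i\lessdot k$.

**Theorem C.** *Let $w$ have length $n$ and all its descents in $\{N_j:j\in\mathbb Z\}$. Let $\eta$ be strict with $|\eta|=n+|\delta|$, and let $u\in S_N$. Assume that $u=1$ or that all $m_j=1$. Then*
$$d^{\mathbf m}_\eta\cdot[E_\eta]\,T_u(\Delta\,\mathfrak S^q_w)\in\mathbb N[q^{\pm1},t^{\pm1}].$$
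*Its value at $q=t=1$ is the number of reduced words of $w$.*

When all $m_j=1$, the theorem says that *every* $\mathfrak S^q_w$ is positive in each of the $N!$ bases $\{T_u^{-1}E_\eta/d_\eta\}$. Classical Macdonald positivity is the case where $N$ is the only descent of $w$.

The proof has two main steps.

1. We identify $f\mapsto[E_\eta]T_u(\Delta f)$ with the character of a fibre of a Procesi bundle on a cyclic quiver variety (§§3–4). A different link between these varieties and the $E_\eta$ appears in [N].
2. A Schubert polynomial is a signed combination of the functions on which this character is visibly positive. We realize its value as the Euler characteristic of a complex, and use tilting coresolutions of Schubert modules to show that the homology lies in degree zero (§5).

The deep external inputs are Theorems 5 and 8. The proof expresses the coefficients of the Kostka polynomials as dimensions, but gives no tableau statistic for them.

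## 2. Conventions

We write $f\doteq g$ if $f=q^it^jg$ for some $i,j\in\mathbb Z$. For real vectors, $v\preceq v'$ means that $v$ lies in the convex hull of the rearrangements of $v'$. We use plethystic notation, with $\operatorname{Exp}=\sum_n h_n$.

Put $X_i=\sum_{k\le i}x_k$. We impose (1), except when speaking of $\mathfrak S_w$ itself. Thus $X_{i-N}=qX_i$ and $X_N=(x_1+\dots+x_N)/(1-q)$.

As in [Ma, BDLM2, La], let
$$T_i=t+\frac{tx_i-x_{i+1}}{x_i-x_{i+1}}(s_i-1),\qquad \omega f=f(qx_N,x_1,\dots,x_{N-1}),$$
$$Y_i=t^{i-N}T_i\cdots T_{N-1}\,\omega\,T_1^{-1}\cdots T_{i-1}^{-1}.$$
Then $Y_iE_\eta=\bar\eta_iE_\eta$, where
$$\bar\eta_i=q^{\eta_i}t^{-\#\{k<i:\eta_k\ge\eta_i\}-\#\{k>i:\eta_k>\eta_i\}}.$$
We use the following standard facts; see [Ma] and [BDLM2, §3].

**(E1)** The polynomial $E_\eta$ is $x^\eta$ plus monomials lower in the Bruhat order, and equals $x^\eta$ at $t=1$. If $[1,N]$ is cut into intervals on each of which $\eta$ is weakly decreasing and $\nu\preceq\eta$, then $\nu=\eta$ or $\nu$ is lower than $\eta$. Also $T_iE_\eta\in\operatorname{span}(E_\eta,E_{s_i\eta})$.

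**(E2)** We have $T_iY_i=Y_{i+1}T_i+(t-1)Y_i$ and $T_iY_{i+1}=Y_iT_i-(t-1)Y_i$. The operator $T_i$ commutes with polynomials in the $Y$'s that are symmetric in $Y_i,Y_{i+1}$.

**(E3)** If $\partial$ is the divided difference of the longest element of $S_m$, then
$$\sum_{\sigma\in S_m}(-t)^{-\ell(\sigma)}T_\sigma=t^{-\binom m2}\prod_{i<k\le m}(tx_i-x_k)\,\partial .$$

**(E4)** If $G=\operatorname{Exp}[X_N]$, then $[E_\eta]G\doteq1/d_\eta$. This combines $G=\sum_\lambda t^{n(\lambda)}P_\lambda/d_\lambda$ from [M1, Ch. VI] with $P_\lambda=d_\lambda\sum_{\eta\in S_N\lambda}E_\eta/d_\eta$ from [Ma].

## 3. Two triangularity properties

Put $g_\nu=\prod_{i=1}^N h_{\nu_i}[X_i-tX_{i-1}]$. Since $g_\nu=x^\nu$ at $t=1$, the $g_\nu$ form a basis of the polynomial ring. The series $\Pi=\sum_\nu g_\nu(x)y^\nu$ is the kernel of Mimachi and Noumi [MN].

For an interval $I=(a,b]\subseteq[1,N]$, the factors of $\Pi$ indexed by $I$ have product
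$$\operatorname{Exp}\Bigl[(X_b-tX_a)\sum_{i\in I}y_i\Bigr]\cdot k_I,\qquad k_I=\prod_{i<j\text{ in }I}(1-x_jy_i)(1-tx_iy_j).\tag{2}$$
Hence $\Pi/k_I$ is symmetric in the $x_i$, $i\in I$, and in the $y_i$, $i\in I$.

For $\epsilon\in[0,1)^N$ and $v\in\mathbb R^N$, define the finite-dimensional spaces
$$\mathcal L_\epsilon(v)=\operatorname{span}\{x^\nu:\nu+\epsilon\preceq v\},\qquad \mathcal U_\epsilon(v)=\operatorname{span}\{g_\nu:\nu+\epsilon\succeq v\}.$$

**Lemma 1.** *Let $\epsilon^+\in[0,1)^N$ be weakly decreasing, $u\in S_N$, and $\epsilon=u^{-1}\epsilon^+$. Then*
$$T_u\mathcal L_\epsilon(v)=\operatorname{span}\{E_\eta:\eta+\epsilon^+\preceq v\},\qquad T_u\,\mathcal U_\epsilon(v)=\operatorname{span}\{E_\eta:\eta+\epsilon^+\succeq v\}.$$

*Proof.* We omit $v$ from the notation. We first show that
$$\epsilon_i\le\epsilon_{i+1}\quad\Longrightarrow\quad T_i\mathcal L_\epsilon=\mathcal L_{s_i\epsilon}\ \text{ and }\ T_i\,\mathcal U_\epsilon=\mathcal U_{s_i\epsilon}.\tag{3}$$
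If $x^\kappa$ occurs in $T_ix^\nu$, then $\kappa=s_i\nu$, or $\kappa$ lies strictly between $\nu$ and $s_i\nu$, or $\kappa=\nu$ and $\nu_i<\nu_{i+1}$. Put $\gamma=\epsilon_{i+1}-\epsilon_i\in[0,1)$. In each case
$$|\kappa_i-\kappa_{i+1}+\gamma|\le|\nu_i-\nu_{i+1}-\gamma|,$$
so $\kappa+s_i\epsilon\preceq\nu+\epsilon$.

Next, $T_i$ acting on $x$ and $s_iT_is_i$ acting on $y$ agree on $\Pi$. By (2) it suffices to check this on $(1-x_2y_1)(1-tx_1y_2)$, where both give
$$t-tx_1y_1-tx_2y_2-(t-1)x_2y_1+t^2x_1x_2y_1y_2.$$
So if $g_\kappa$ occurs in $T_ig_\nu$, then $x^{s_i\nu}$ occurs in $T_ix^{s_i\kappa}$, which gives $\nu+\epsilon\preceq\kappa+s_i\epsilon$. We have proved two inclusions, and (3) follows by comparing dimensions.

The operator $\omega$ sends $x^\nu$ and $g_\nu$ to $q^{\nu_1}x^{\nu'}$ and $q^{\nu_1}g_{\nu'}$, where $\nu'=(\nu_2,\dots,\nu_N,\nu_1)$. It therefore rotates the subscript $\epsilon$.

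Now apply $Y_i$ to $\mathcal L_{\epsilon^+}$ or $\mathcal U_{\epsilon^+}$. The factors $T_k^{-1}$ move the entry $\epsilon^+_i$ to the first place, past weakly larger entries. Then $\omega$ moves it to the last place, and the factors $T_k$ return it to place $i$, past weakly smaller entries. By (3), both spaces are $Y_i$-stable.

The joint spectrum of the $Y_i$ is simple, so each space is spanned by the $E_\eta$ it contains. Setting $t=1$ shows that $E_\eta$ has nonzero coefficient on $x^\eta$ and on $g_\eta$. Counting dimensions proves the case $u=1$. The general case follows by applying (3) along a reduced word of $u$. ∎

Let $\mathcal O$ be the localization of $\mathbb Q[q,t]$ at the ideal $(q,t)$. Note that $\mathcal O\cap\mathbb N[q^{\pm1},t^{\pm1}]=\mathbb N[q,t]$.

**Lemma 2.** *The $E_\eta$ form an $\mathcal O$-basis of $\mathcal O[x_1,\dots,x_N]$.*

*Proof.* Take $\epsilon^+$ strictly decreasing and put $I=\{\nu:\nu+\epsilon^+\succeq\eta+\epsilon^+\}$. By Lemma 1, $E_\eta$ is a combination of the $g_\nu$ with $\nu\in I$, and its coefficient on $x^\kappa$ is $\delta_{\kappa\eta}$ for $\kappa\in I$.

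The matrix of this linear system has entries in $\mathcal O$. At $q=t=0$ we have $g_\nu=\prod_i h_{\nu_i}(x_1,\dots,x_i)$, so the matrix becomes unitriangular in lexicographic order. It is thus invertible over $\mathcal O$, and $E_\eta\in\mathcal O[x]$. Now use (E1). ∎

Call an $r$-tuple of partitions $\mu=(\mu^1,\dots,\mu^r)$ *short* if $\ell(\mu^j)\le m_j$ for all $j$. We then regard $\mu$ as a vector in $\mathbb N^N$. Let $\mathcal R_n$ be the space of homogeneous polynomials of degree $n$ that are symmetric in each block. For short $\mu$ of size $n$ put
$$B_\mu=\prod_j s_{\mu^j}[X_{N_j}-X_{N_{j-1}}],\qquad B'_\mu=\prod_j s_{\mu^j}[X_{N_j}-tX_{N_{j-1}}].$$
The $B_\mu$ form a basis of $\mathcal R_n$, and $B'_\mu=B_\mu$ at $t=1$.

**Lemma 3.** *The polynomial $\Delta B'_\mu$ is a scalar multiple of $\sum_\sigma\operatorname{sgn}(\sigma)\,g_{\sigma(\mu+\delta)}$, summed over the permutations preserving the blocks.*

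*Proof.* For a block $I$ write $k_I=\prod_{i\in I}f_i(y_i)$, where
$$f_i(y)=\prod_{j\in I,\,j>i}(1-x_jy)\prod_{j\in I,\,j<i}(1-tx_jy).$$
Each $f_i$ has degree less than $|I|$. So the antisymmetrization of $k_I$ in $y$ is $\det(f_i(y_j))=D(x)\prod_{i<j}(y_i-y_j)$, with $D$ homogeneous of degree $\binom{|I|}2$.

If $x_j=tx_i$ with $i<j$, then $f_i,\dots,f_j$ have a common factor with quotients of degree less than $j-i$. They are therefore linearly dependent. Hence $D$ is a scalar multiple of $\prod_{i<j}(tx_i-x_j)$.

Antisymmetrize $\Pi$ in $y$ on every block and take the coefficient of $y^{\mu+\delta}$. By (2) and the Cauchy identity, the sum in the statement equals $c\,\Delta B'_\mu$ for a scalar $c$. Since the $g_\nu$ are independent, $c\ne0$. ∎

From here through §6, fix the data of Theorem C. Let $\epsilon^+$ equal $(r-j)/r$ on the $j$th block. By hypothesis $\epsilon=u^{-1}\epsilon^+$ is constant on blocks; call its values $e_1,\dots,e_r$. Define a short $\lambda$ by $\lambda+\delta=u^{-1}\eta$, and put
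$$\psi(f)=[E_\eta]\,T_u(\Delta f)\qquad(f\in\mathcal R_n).$$

For any $r$-tuple of partitions $\mu$ of size $n$, define a partition $\tau(\mu)$ by
$$\{\tau(\mu)_k-k+N:k\ge1\}=\{r(\mu^j_k-k+m_j+e_j):1\le j\le r,\ k\ge1\}.$$
This inverts the $r$-quotient map, for a fixed $r$-core and a fixed ordering of the components. Write $\mu\trianglerighteq\kappa$ if $\tau(\mu)$ dominates $\tau(\kappa)$.

The tuple $\mu$ is short exactly when $\ell(\tau(\mu))\le N$. Therefore
$$\mu\trianglerighteq\lambda\quad\Longrightarrow\quad\mu\text{ is short}.\tag{4}$$
For short $\mu$, the nonnegative elements of the set above are the entries of $r(\mu+\delta+\epsilon)$. So for short tuples, $\mu\trianglerighteq\kappa$ means $\mu+\delta+\epsilon\succeq\kappa+\delta+\epsilon$.

**Proposition 4.** *Let $\mu$ be short. Then $\psi(B_\mu)=0$ unless $\mu\trianglerighteq\lambda$, and $\psi(B'_\mu)=0$ unless $\mu\trianglelefteq\lambda$.*

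*Proof.* Every monomial $x^\nu$ of $\Delta B_\mu$ satisfies $\nu\preceq\mu+\delta$ on each block. Thus $\Delta B_\mu\in\mathcal L_\epsilon(\mu+\delta+\epsilon)$. By Lemma 3, $\Delta B'_\mu\in\mathcal U_\epsilon(\mu+\delta+\epsilon)$. Apply Lemma 1. ∎

## 4. Fibres of Procesi bundles

Let $W=(\mathbb Z/r)^n\rtimes S_n$. For a $W$-module $M$ and $\mathbf i\in\mathbb Z^n$, let $M_{\mathbf i}$ be its $(\mathbb Z/r)^n$-weight space of weight $\mathbf i$ mod $r$. The irreducible $W$-module labelled $\mu$ has the outer product of the Specht modules of the $\mu^j$ as its $\mathbf i$-weight space, where $\mathbf i$ has $|\mu^j|$ entries equal to $j$.

Let $\mathcal A=\mathbb C[\xi_1,\dots,\xi_n,\zeta_1,\dots,\zeta_n]\rtimes W$, where $\xi_a$ raises the $a$th coordinate of a weight by one and $\zeta_a$ lowers it by one. We record bidegrees as monomials, with $\deg\xi_a=\alpha$ and $\deg\zeta_a=\beta$. Extend scalars to $\mathbb Q(\alpha,\beta)$ by
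$$q=\alpha^r,\qquad t=(\alpha\beta)^{-1}.$$

**Theorem 5** ([BK, BF, Lo, G, P]). *There is a smooth variety $\mathcal X$ with an action of $(\mathbb C^*)^2$, whose fixed points $z_\kappa$ are indexed by the $r$-tuples of partitions of size $n$. It carries an equivariant vector bundle $\mathcal P$ with a compatible action of the bigraded algebra $\mathcal A$, such that:*

1. *Every fibre is the regular representation of $W$, and $R\Gamma(\mathcal P\otimes-)$ is an equivalence $D^b(\operatorname{Coh}\mathcal X)\to D^b(\mathcal A\text{-mod})$.*
2. *$\mathcal P$ is flat over $\mathbb C[\xi]$.*
3. *If $z_\kappa$ lies in the support of the $\mu$-isotypic part of $\mathcal P/\sum_a\xi_a\mathcal P$, then $\mu\trianglerighteq\kappa$.*

Here $\mathcal X$ is a cyclic quiver variety and $\mathcal P$ is its Procesi bundle. Part 1 is due to Bezrukavnikov and Kaledin [BK]. The support theorem is [BF, Theorem 1.1]. For parts 2 and 3 with arbitrary generic stability, see [Lo, §5, in particular Proposition 5.3]. The geometric order used there implies the dominance order for the corresponding twisted quotient bijection. This is [G, Proposition 7.10], with the proof corrected in [P, Corollary 1.6].

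Our $\tau$ is the twisted quotient bijection of the affine permutation with values $r(m_j+e_j)-N$. The labellings in these sources differ by renumbering or transposing the components, which does not affect the statement. Indeed, the family of twisted dominance orders is stable under renumbering, and under transposing all components while reversing the order. Transposition alone amounts to tensoring $\mathcal P$ with the sign character of $S_n$.

Let $M^\kappa$ be the fibre of $\mathcal P$ at $z_\kappa$. It is a bigraded $\mathcal A$-module. By part 2, the Koszul complex of $\xi$ on $\mathcal P$ is a locally free resolution of $\mathcal P/\sum\xi_a\mathcal P$. Unless $\mu\trianglerighteq\kappa$, its $\mu$-part is exact near $z_\kappa$, and hence exact on the fibre. Thus
$$\mu\text{ occurs in some }\operatorname{Tor}^{\mathbb C[\xi]}_p(M^\kappa,\mathbb C)\quad\Longrightarrow\quad\mu\trianglerighteq\kappa.\tag{5}$$

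Let $Z_1,\dots,Z_r$ be independent alphabets, extended by $Z_{j-r}=qZ_j$. Let $\widehat{\mathcal R}_n$ be the space of symmetric functions of degree $n$ in these alphabets. Define a functional $\chi_\kappa$ on $\widehat{\mathcal R}_n$ by
$$\chi_\kappa\Bigl(\prod_c p_{|c|}[Z_{i_c}]\Bigr)=\alpha^{-|\mathbf i|}\operatorname{tr}_{\alpha,\beta}(\sigma\mid M^\kappa_{\mathbf i}).\tag{6}$$
Here $\sigma\in S_n$ fixes $\mathbf i\in\mathbb Z^n$, the product is over the cycles $c$ of $\sigma$, the number $i_c$ is the value of $\mathbf i$ on $c$, and $|\mathbf i|=\sum_a i_a$. The definition is consistent, because lowering $i_c$ by $r$ multiplies both sides by $q^{|c|}$.

For a family of partitions $\rho=(\rho^j)_{j\in\mathbb Z}$ of total size $n$, the Frobenius formula gives
$$\chi_\kappa\Bigl(\prod_j s_{\rho^j}[Z_j]\Bigr)=\alpha^{-|\mathbf i|}\dim_{\alpha,\beta}\bigl(\mathsf e_\rho M^\kappa_{\mathbf i}\bigr).\tag{7}$$
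Here $\mathbf i$ has $|\rho^j|$ entries equal to $j$, and $\mathsf e_\rho$ is the corresponding product of Young idempotents. In particular $\chi_\kappa(h_n[Z_r])$ is a monomial in $\alpha,\beta$.

Put $\widehat B_\mu=\prod_js_{\mu^j}[Z_j-Z_{j-1}]$ and $\widehat B'_\mu=\prod_js_{\mu^j}[Z_j-tZ_{j-1}]$. The next lemma recovers the two triangularities of wreath Macdonald polynomials in our conventions.

**Lemma 6.** *We have $\chi_\kappa(\widehat B_\mu)=0$ unless $\mu\trianglerighteq\kappa$, and $\chi_\kappa(\widehat B'_\mu)=0$ unless $\mu\trianglelefteq\kappa$.*

*Proof.* Tensoring a module with $\sum_p(-1)^p\wedge^p\langle\xi\rangle$ replaces each $p_k[Z_j]$ in (6) by $p_k[Z_j-Z_{j-1}]$. Tensoring with $\sum_p(-1)^p\wedge^p\langle\zeta\rangle^*$ replaces it by $p_k[Z_j-tZ_{j-1}]$. So the first claim follows from (5).

The Koszul resolution in $\xi,\zeta$ now gives
$$\sum_p(-1)^p\dim_{\alpha,\beta}\operatorname{Ext}^p_{\mathcal A}(M^\nu,M^\kappa)=\sum_\mu\overline{\chi_\nu(\widehat B_\mu)}\,\chi_\kappa(\widehat B'_\mu),$$
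where the bar inverts $\alpha$ and $\beta$. By Theorem 5(1), the left side is the equivariant Euler form of two skyscraper sheaves. It vanishes for $\nu\ne\kappa$, and it is nonzero for $\nu=\kappa$ because the fixed points are isolated. Inverting the triangular matrix $(\overline{\chi_\nu(\widehat B_\mu)})$ gives the second claim. ∎

**Proposition 7.** *The functional $\chi_\lambda$ factors through the map $\widehat{\mathcal R}_n\to\mathcal R_n$, $Z_j\mapsto X_{N_j}$. On $\mathcal R_n$, the functional $\psi$ is a scalar multiple of $\chi_\lambda$.*

*Proof.* The $\widehat B_\mu$ form a basis of $\widehat{\mathcal R}_n$. The map sends $\widehat B_\mu$ to $B_\mu$ if $\mu$ is short, and to $0$ otherwise. So (4) and Lemma 6 give the first claim.

Consider the $B_\mu$ with $\mu$ short and $\mu\not\trianglerighteq\lambda$, together with the $B'_\mu$ with $\mu\triangleright\lambda$. They are linearly independent, as one sees at $t=1$, so they span a hyperplane of $\mathcal R_n$. Both $\psi$ and the nonzero functional $\chi_\lambda$ vanish on it, by Proposition 4 and Lemma 6. ∎

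## 5. Positivity on Schubert polynomials

Let $\mathsf B\subset GL_d$ be the stabilizer of the coordinate flag $\mathbb C^1\subset\mathbb C^2\subset\cdots$. For $v\in S_d$, the Kraśkiewicz–Pragacz module $\mathrm{KP}_v$ is the $\mathsf B$-submodule of a tensor product of exterior powers of $\mathbb C^d$ generated by
$$\bigotimes_k\ \bigwedge_{i<k,\ v(i)>v(k)}\mathbf e_i .$$
Its character is the Schubert polynomial of $v$ [KP].

**Theorem 8** (Watanabe [W]). *The modules $\mathrm{KP}_v$, $v\in S_d$, are the standard objects of a highest weight category of $\mathsf B$-modules in which $\bigotimes_{i<d}\wedge^\bullet\mathbb C^i$ is a full tilting module.*

A standard object has a finite tilting coresolution. So there is an exact sequence
$$0\to\mathrm{KP}_v\to L^0\to\dots\to L^k\to0\tag{8}$$
in which each $L^a$ is a direct sum of summands of modules $\bigotimes_{i<d}\wedge^{l_i}\mathbb C^i$ with $\sum l_i=\ell(v)$. We need a parabolic version.

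**Lemma 9.** *Let $\mathsf P\supseteq\mathsf B$ be the stabilizer of a partial flag $V_\bullet$. Suppose $v$ has length $n$ and its descents are among the numbers $\dim V_j$. Then $\mathrm{KP}_v$ is a $\mathsf P$-module, and it has a finite coresolution by direct sums of $\mathsf P$-summands of modules $V_{i_1}\otimes\dots\otimes V_{i_n}$.*

*Proof.* If $v(i)<v(i+1)$, every wedge in the generator that contains $\mathbf e_i$ also contains $\mathbf e_{i+1}$. So the generator is killed by the negative root vectors of $\mathsf P$, and $\mathrm{KP}_v$ is $\mathsf P$-stable.

Apply the functor $\operatorname{Ind}L=H^0(\mathsf P/\mathsf B,\mathsf P\times^{\mathsf B}L)$ to (8). It fixes the $\mathsf P$-module $\mathrm{KP}_v$, with no higher cohomology. Let $\underline i$ be the largest of the numbers $0,\dim V_j$ that is at most $i$. We claim that
$$R\operatorname{Ind}\bigotimes_i\wedge^{l_i}\mathbb C^i=\bigotimes_i\wedge^{l_i}\mathbb C^{\underline i}\qquad\text{in degree }0 .$$

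The module $\mathbb C^i$ gives the tautological bundle $\mathcal K_i$. Push forward by forgetting the subspaces $\mathcal K_i$ with $i\ne\underline i$, in increasing order of $i$. Each step is the bundle of hyperplanes in $\mathcal K_{i+1}/\mathbb C^{\underline i}$. Only the factor $\wedge^{l_i}\mathcal K_i$ varies along its fibres, and $\mathcal K_i/\mathbb C^{\underline i}$ restricts to $\Omega^1(1)$ on them. For $k\ge1$ the bundle $\Omega^k(k)$ on projective space has no cohomology. So the derived direct image of $\wedge^{l_i}\mathcal K_i$ is $\wedge^{l_i}\mathbb C^{\underline i}$, proving the claim.

All terms of (8) are therefore acyclic for $\operatorname{Ind}$, and the induced sequence is the required coresolution. ∎

**Proposition 10.** *We have $\chi_\lambda(\mathfrak S^q_w)\in\mathbb N[\alpha^{\pm1},\beta^{\pm1}]$. Its value at $\alpha=\beta=1$ is the number of reduced words of $w$.*

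*Proof.* Write $M=M^\lambda$. Choose $j_0<j_1$ such that $w$ is supported in $(N_{j_0},N_{j_1}]$. The descent condition gives an identity in free variables
$$\mathfrak S_w=\sum_\rho c_\rho\prod_{j=j_0}^{j_1}s_{\rho^j}[X_{N_j}],\qquad c_\rho\in\mathbb Z.\tag{9}$$
By (7), $\chi_\lambda(\mathfrak S^q_w)$ is a Laurent polynomial.

At $\alpha=\beta=1$, the quantity (7) is the dimension of $\mathsf e_\rho\mathbb CS_n$, since $M$ is the regular representation. This equals the coefficient in $\prod_js_{\rho^j}[X_{N_j}]$ of a squarefree monomial in variables of very negative index. The same coefficient in $\mathfrak S_w$ counts reduced words, which proves the second claim.

Fix a monomial $z$ in $\alpha,\beta$. We show that its coefficient is nonnegative.

*Step 1: passing to a linear quiver.* Let $C$ be the path algebra of $j_0\to j_0+1\to\dots\to j_1$, and let $\mathcal C=C^{\otimes n}\rtimes S_n$. For a bigraded $\mathbb C[\xi]\rtimes W$-module $F$, put
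$$F^z=\bigoplus_{\mathbf i\in[j_0,j_1]^n}\bigl(\text{the part of }F_{\mathbf i}\text{ of degree }z\alpha^{|\mathbf i|}\bigr).$$
This is a $\mathcal C$-module in which the arrows of the $a$th factor act by $\xi_a$. The functor $F\mapsto F^z$ is exact.

Let $F_\bullet\to M$ be the minimal bigraded $W$-equivariant free resolution over $\mathbb C[\xi]$. It has length at most $n$, and $F_p=\mathbb C[\xi]\otimes\operatorname{Tor}_p(M,\mathbb C)$. Thus $F^z_\bullet$ is a finite resolution of $M^z$ by finite-dimensional $\mathcal C$-modules.

*Step 2: the terms of the resolution.* Let $U=\bigoplus_{j\in\mathbb Z/r}U_j$, where $U_j$ has weight $j$ and dimension $m_j$. By (4) and (5), every constituent of $\operatorname{Tor}_p(M,\mathbb C)$ is short. By Schur–Weyl duality it occurs in $U^{\otimes n}$. Hence $F_p$ is a finite sum of shifted summands of $\widetilde V^{\otimes n}$, where $\widetilde V=\mathbb C[\xi]\otimes U$ involves a single variable $\xi$.

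The weight spaces $\widetilde V_j=\bigoplus_{i\le j}\xi^{j-i}U_i$, for $j_0\le j\le j_1$, form a $C$-module $\widetilde V_\bullet$. We have $\bigoplus_{z'}(\widetilde V^{\otimes n})^{z'}=\widetilde V_\bullet^{\otimes n}$. As $c\to-\infty$, the $C$-module $\widetilde V_\bullet$ is the union of its submodules
$$V_j=\bigoplus_{c<i\le j}\xi^{j-i}U_i .$$
A finite-dimensional summand of $\widetilde V_\bullet^{\otimes n}$ lies in $V_\bullet^{\otimes n}$ for $c\ll0$, and is then a summand of it.

Fix $c$ so that every $F^z_p$ is a direct sum of summands of $Q=V_\bullet^{\otimes n}$. The arrows of $V_\bullet$ are injective, so $V_\bullet$ is a partial flag with $\dim V_j=N_j-N_c$.

*Step 3: a complex over a Schur algebra.* Let $\mathsf P$ be the stabilizer of $V_\bullet$ and let $\mathfrak p=\operatorname{End}_C(V_\bullet)$. Put
$$\mathcal E=\operatorname{End}_{\mathcal C}(Q)=(\mathfrak p^{\otimes n})^{S_n}.$$
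Finite-dimensional $\mathcal E$-modules are the same as polynomial representations of $\mathsf P$ of degree $n$.

Let $R_p=\operatorname{Hom}_{\mathcal C}(Q,F^z_p)$. By Step 2, each $R_p$ is a projective right $\mathcal E$-module, and evaluation gives $R_\bullet\otimes_{\mathcal E}Q\cong F^z_\bullet$. Write $\mathcal H_p(L)=H_p(R_\bullet\otimes_{\mathcal E}L)$. Then
$$\mathcal H_0(Q)=M^z,\qquad \mathcal H_p(Q)=0\quad(p>0).\tag{10}$$

The Euler characteristic of $\mathcal H_\bullet(L)$ is additive in $L$, so it depends only on the character of $L$. For the summand $\mathsf e_\rho(V_{i_1}\otimes\dots\otimes V_{i_n})$ of $Q$, it is the coefficient of $z$ in (7), by (10).

Let $v$ be $w$ regarded as a permutation of the interval $(N_c,N_{j_1}]$. The character of $\mathrm{KP}_v$ is (9) with $x_i=0$ for $i\le N_c$. Therefore
$$[z]\,\chi_\lambda(\mathfrak S^q_w)=\sum_p(-1)^p\dim\mathcal H_p(\mathrm{KP}_v).$$

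*Step 4: vanishing.* Suppose $0\to L'\to L\to L''\to0$ is exact and $\mathcal H_{>0}$ vanishes on $L$ and $L''$. Then it vanishes on $L'$, by the exact sequence $\mathcal H_{p+1}(L'')\to\mathcal H_p(L')\to\mathcal H_p(L)$.

By (10), $\mathcal H_{>0}$ vanishes on every term of the coresolution in Lemma 9. Working from the right end gives $\mathcal H_{>0}(\mathrm{KP}_v)=0$. Hence
$$[z]\,\chi_\lambda(\mathfrak S^q_w)=\dim\mathcal H_0(\mathrm{KP}_v)\ge0.\qquad∎$$

## 6. Proof of Theorem C

It remains to find the scalar in Proposition 7.

**Lemma 11.** $\psi(h_n[X_N])\doteq1/d^{\mathbf m}_\eta$.

*Proof.* The series $G$ is symmetric. If all $m_j=1$, the lemma follows from $T_uG=t^{\ell(u)}G$ and (E4).

Now let $u=1$, and put $\Theta=\prod_{i\lessdot k}(Y_i-tY_k)$. Multiplication by $G$ commutes with the $T_i$, and $\omega G=(1-x_N)G$. So $G^{-1}Y_iG$ preserves polynomials and raises degrees by at most one. Hence $\Theta G=fG$ for a polynomial $f$ of degree at most $|\delta|$.

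By (E2), $T_if=-f$ whenever $i\lessdot i+1$. By (E3), $\Delta$ divides $f$. Thus $\Theta G=c\,\Delta G$ for a scalar $c$.

Let $\eta$ be strict and $i\lessdot k$. No entry between positions $i$ and $k$ equals $\eta_k$. Comparing the definitions of $l$ and $\bar\eta$ then shows that the factor of $d_\eta$ at the cell $(i,\eta_k+1)$ is $1-t^{-1}\bar\eta_i/\bar\eta_k$. By (E4), for every strict $\eta$,
$$c\,[E_\eta](\Delta G)=\prod_{i\lessdot k}(\bar\eta_i-t\bar\eta_k)\cdot[E_\eta]G\doteq\frac{(-1)^{|\delta|}}{d^{\mathbf m}_\eta}.$$
For $\eta=\delta$ we have $d^{\mathbf m}_\delta=1$, and $[E_\delta]\Delta=t^{|\delta|}$ by (E1). So $c\doteq(-1)^{|\delta|}$, and the lemma follows. ∎

Recall that $\chi_\lambda(h_n[X_N])$ is a monomial. By Proposition 7 and Lemma 11, $d^{\mathbf m}_\eta\psi$ is $\chi_\lambda$ times a monomial in $\alpha,\beta$. Proposition 10 now shows that $d^{\mathbf m}_\eta\psi(\mathfrak S^q_w)$ lies in
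$$\mathbb N[\alpha^{\pm1},\beta^{\pm1}]\cap\mathbb Q(q,t)=\mathbb N[q^{\pm1},t^{\pm1}]$$
and has the stated value at $q=t=1$. This proves Theorem C. ∎

## 7. Proof of Theorem B

In this section and the next we use a classical fact; see [M2, Chs. I and IV] and [RS].

**(V)** Suppose the Lehmer code $c$ of a permutation weakly increases and then weakly decreases. Then the permutation is vexillary, and its Schubert polynomial is the key polynomial $K_c$. It is also the flagged Schur function whose shape is the sorted code and whose rows of length $p$ have entries at most $\max\{i:c_i\ge p\}$.

We recall the definitions from [La, LP]. Let $X=x_1+x_2+\cdots$ be an ordinary infinite alphabet. The $m$-symmetric functions are the combinations of products $f(x_1,\dots,x_m)g[X]$. Bases are indexed by pairs $\Lambda=(\mathbf a;\lambda)$, where $\mathbf a\in\mathbb N^m$ and $\lambda$ is now an ordinary partition.

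Put $H_{\mathbf a}=x^{\mathbf a}$ if $\mathbf a$ is weakly decreasing, and $H_{s_i\mathbf a}=T_iH_{\mathbf a}$ if $a_i>a_{i+1}$. These polynomials form a basis of $\mathbb Z[t][x_1,\dots,x_m]$. Let $\operatorname{Inv}\mathbf a=\#\{i<j:a_i<a_j\}$. The basis $H_{\mathbf a}\,p_\lambda[X]$ is orthogonal for two scalar products, $\langle\,,\rangle$ and $\langle\,,\rangle_{q,t}$, with squared norms
$$t^{\operatorname{Inv}\mathbf a}z_\lambda\qquad\text{and}\qquad q^{|\mathbf a|}t^{\operatorname{Inv}\mathbf a}z_\lambda\prod_i\frac{1-q^{\lambda_i}}{1-t^{\lambda_i}}.$$
The plethysm $X\mapsto X/(1-t)$ acts only on the factor $g[X]$.

The diagram of $\Omega=(\mathbf b;\mu)$ is that of the partition $\nu=\mathbf b\cup\mu$, with a circle labelled $k$ ending a row of length $b_k$. Among rows of equal length, the circled rows come first, in the order of their labels. If $\mathbf b$ is weakly decreasing, then
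$$s^*_\Omega=\det\bigl(h_{\nu_i-i+j}[X+x_1+\dots+x_{f_i}]\bigr),$$
where $f_i$ counts the circles weakly above row $i$. In general $s^*_\Omega=T_us^*_{(\mathbf b^+;\mu)}$, where $\mathbf b^+$ is the decreasing rearrangement of $\mathbf b$ and $u\in S_m$ is the shortest permutation taking $\mathbf b^+$ to $\mathbf b$. Thus $\ell(u)=\operatorname{Inv}\mathbf b$. The $s_\Lambda$ are defined by $\langle s_\Lambda,s^*_\Omega\rangle=\delta_{\Lambda\Omega}t^{\operatorname{Inv}\mathbf b}$.

Fix $N>m+|\Lambda|$. Restricting $m$-symmetric functions of this degree to $x_1,\dots,x_N$ loses nothing. Put $\eta=(\mathbf a,\lambda,0,\dots,0)$.

The polynomial $P_\Lambda$ is a Hecke symmetrization in the last $N-m$ variables, and lies in the span of the $E_\kappa$ with $\kappa\in S_{N-m}\eta$. The $P_\Lambda$ are unitriangular with respect to the monomial basis $m_\Lambda$ [La]. Hence $[E_\eta]P_\Lambda=1$, by (E1).

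Concha and Lapointe [CL] proved that the $P_\Lambda$ are orthogonal for $\langle\,,\rangle_{q,t}$ and computed their norms; see also [LP, §3]. The integral form is $J_\Lambda=c_\Lambda P_\Lambda$, where $c_\Lambda=\prod_s(1-q^{a(s)}t^{\ell(s)+1})$ is the denominator in their formula. That formula reads
$$\langle J_\Lambda,P_\Lambda\rangle_{q,t}\doteq\prod_s\bigl(1-q^{\tilde a(s)+1}t^{\tilde\ell(s)}\bigr).$$
Here $\tilde a(s)$ counts the squares to the right of $s$. The number $\tilde\ell(s)$ counts the squares below $s$ and the circles in its column whose label is smaller than that of its row, an uncircled row having label $\infty$. This is the statistic $l(i,j)$ of $\eta$, so the product is $d_\eta$. Thus for $m$-symmetric $f$,
$$\langle J_\Lambda,f\rangle_{q,t}\doteq d_\eta\,[E_\eta]f.\tag{11}$$

**Positivity.** Define
$$\vartheta\bigl(f(x_1,\dots,x_m)\,g[X]\bigr)=f(x_1/q,\dots,x_m/q)\,g[X/(1-q)].$$
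Comparing the two scalar products gives
$$K_{\Omega\Lambda}=t^{-\ell(u)}\langle J_\Lambda[X/(1-t)],s^*_\Omega\rangle=t^{-\ell(u)}\langle J_\Lambda,\vartheta s^*_\Omega\rangle_{q,t}.\tag{12}$$
The map $\vartheta$ commutes with $T_u$. In $N$ variables it sends the alphabet $X+x_1+\dots+x_k$ to $X_{N+k}$. So $\vartheta s^*_\Omega=T_u\det(h_{\nu_i-i+j}[X_{N+f_i}])$.

Let $w$ have code $(\dots,0,\mu_{\ell(\mu)},\dots,\mu_1,b^+_1,\dots,b^+_m,0,\dots)$, with $\mu_1$ in position $N$. The flag given by (V) agrees with $N+f_i$ on the last row of each length. Columns increase strictly and $0\le f_{i+1}-f_i\le1$, so the two flags admit the same tableaux. By the flagged Jacobi–Trudi formula, $\vartheta s^*_\Omega=T_u\mathfrak S^q_w$.

Now (11), (12) and Theorem C give $K_{\Omega\Lambda}\in\mathbb N[q^{\pm1},t^{\pm1}]$.

**Polynomiality.** We show that $K_{\Omega\Lambda}\in\mathcal O$. Distinct $P_\Gamma$ involve disjoint sets of the $E_\kappa$. By unitriangularity, $P_\Lambda$ is therefore the part of the $E$-expansion of $m_\Lambda$ with $\kappa\in S_{N-m}\eta$. Lemma 2 gives
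$$P_\Lambda\in\mathcal O[x].\tag{13}$$
So $J_\Lambda[X/(1-t)]$ and $s^*_{(\mathbf b^+;\mu)}$ are $\mathcal O$-combinations of the $H_{\mathbf c}\,p_\rho[X]$. By (12), it suffices to show that $\langle T_uH_{\mathbf c},H_{\mathbf c'}\rangle\in t^{\ell(u)}\mathbb Z[t]$.

This pairing vanishes unless $\mathbf c=v\mathbf c^+$ and $\mathbf c'=v'\mathbf c^+$ for the same weakly decreasing $\mathbf c^+$. Take $v$ and $v'$ shortest. Let $\operatorname{tr}$ be the standard trace of the Hecke algebra, so that $\operatorname{tr}(T_yT_{y'})=t^{\ell(y)}\delta_{yy',1}$. For every $h$ in the Hecke algebra,
$$\langle h\,x^{\mathbf c^+},H_{\mathbf c'}\rangle=\sum_{y\in\operatorname{Stab}(\mathbf c^+)}\operatorname{tr}(h\,T_yT_{v'^{-1}}),$$
as one checks on shortest coset representatives. For $h=T_uT_v$, the right side is $\operatorname{tr}(T_uh')$ with $h'$ defined over $\mathbb Z[t]$. It is therefore divisible by $t^{\ell(u)}$. This proves Theorem B. ∎

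## 8. Proof of Theorem A

Fix a fermionic degree $m\ge1$; the case $m=0$ is contained in Theorem B. For a symmetric superpolynomial $f$ of this degree, let $f^\flat$ be its coefficient of $\theta_1\cdots\theta_m$ divided by $\prod_{i<k\le m}(x_i-x_k)$. With $\delta=(m-1,\dots,0)$ we have
$$p_\Lambda^\flat=s_{\Lambda^a-\delta}(x_1,\dots,x_m)\,p_{\Lambda^s}[X].$$
The $p_\Lambda$ are orthogonal for the two scalar products $\langle\!\langle\,,\rangle\!\rangle$ and $\langle\!\langle\,,\rangle\!\rangle_{q,t}$ of [JL], with squared norms
$$z_{\Lambda^s}\qquad\text{and}\qquad q^{|\Lambda^a|}z_{\Lambda^s}\prod_i\frac{1-q^{\Lambda^s_i}}{1-t^{\Lambda^s_i}}.$$

Let $s^*_\Omega$ be the basis dual to $s_\Omega$ for $\langle\!\langle\,,\rangle\!\rangle$. We first identify it with the Schubert polynomials of two-step flag varieties. Let $w_\Omega$ have code
$$(\dots,\Omega^s_2,\ \Omega^s_1,\ \Omega^a_m,\ \Omega^a_{m-1}-1,\ \dots,\ \Omega^a_1-m+1,\ 0,\dots),$$
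with $\Omega^s_1$ in position $N$. Its descents lie in $\{N,N+m\}$. So $\mathfrak S_{w_\Omega}=\sigma_\Omega(X_N;x_{N+1},\dots,x_{N+m})$ for a function $\sigma_\Omega(Z;y)$ symmetric in $Z$ and in $y$.

**Lemma 12.** $(s^*_\Omega)^\flat=\sigma_\Omega(X;x_1,\dots,x_m)$.

*Proof.* By the formula for $p^\flat_\Lambda$, it suffices to prove
$$\sum_\Omega s^\flat_\Omega(x)\,\sigma_\Omega(Z;y)=\operatorname{Exp}[XZ]\prod_{i,k\le m}(1-x_iy_k)^{-1}.\tag{14}$$
We start from Lascoux's Cauchy identity [Las] for Demazure atoms $\widehat K$ and key polynomials $K$:
$$\sum_{\kappa\in\mathbb N^L}\widehat K_\kappa(x)K_{\kappa^R}(z)=\prod_{i+j\le L+1}(1-x_iz_j)^{-1}.$$
Here $R$ denotes reversal. Put $Z=z_1+\dots+z_{L-m}$ and $y_k=z_{L-m+k}$.

Let $\pi$ be the longest isobaric divided difference in $x_{m+1},\dots,x_L$. Let $\partial^x$ and $\partial^y$ be the longest divided differences in $x_1,\dots,x_m$ and in $y$. Apply $(-1)^{\binom m2}\partial^x\partial^y\pi$ to both sides.

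On the left, $\pi$ kills $\widehat K_\kappa$ unless $\kappa_{m+1}\ge\dots\ge\kappa_L$, and $\partial^y$ kills $K_{\kappa^R}$ unless $\kappa_1<\dots<\kappa_m$. The surviving terms have $\kappa=((\Omega^a)^R,\Omega^s)$. By [JL, Lemma 2], $(-1)^{\binom m2}\partial^x\pi\widehat K_\kappa=s^\flat_\Omega$. By (V), $K_{\kappa^R}$ is the Schubert polynomial with code $((\Omega^s)^R,\Omega^a)$. A divided difference at a descent replaces code entries $(c,c')$ by $(c',c-1)$, so $\partial^yK_{\kappa^R}=\sigma_\Omega$.

The right side is the product of $\operatorname{Exp}[(x_1+\dots+x_m)Z]$ and two smaller staircase kernels. One is in $x_{m+1},\dots,x_L$ and $Z$, and the other is in $x_1,\dots,x_m$ and $y$. The preceding computation in the extreme cases $m=0$ and $m=L$ shows that the operators turn each into the full Cauchy kernel $\sum_\rho s_\rho s_\rho$. Letting $L\to\infty$ gives (14). ∎

Take $N>m+|\Lambda|$, the blocks $\mathbf m=(m,1,\dots,1)$, and the strict composition $\eta=(\Lambda^a,\Lambda^s,0,\dots,0)$. Define a superpolynomial $F$ by $F^\flat=\vartheta((s^*_\Omega)^\flat)$. By Lemma 12, $F^\flat=\mathfrak S^q_{w_\Omega}$ in $N$ variables. Comparing the scalar products gives
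$$K_{\Omega\Lambda}=\langle\!\langle\varphi^{-1}J_\Lambda,s^*_\Omega\rangle\!\rangle\doteq\langle\!\langle J_\Lambda,F\rangle\!\rangle_{q,t}.\tag{15}$$

The $P_\Lambda$ are orthogonal for $\langle\!\langle\,,\rangle\!\rangle_{q,t}$. The norm formula of González and Lapointe [GL] reads
$$\langle\!\langle J_\Lambda,P_\Lambda\rangle\!\rangle_{q,t}=q^{|\Lambda^a|}\prod_{s\in\mathcal B\Lambda}\bigl(1-q^{a_{\Lambda^*}(s)+1}t^{l_{\Lambda^\circledast}(s)}\bigr)\doteq d^{\mathbf m}_\eta.\tag{16}$$
For the last step, the cells $(i,\eta_k+1)$ with $i<k\le m$ are exactly the squares outside $\mathcal B\Lambda$. On the other cells, $l(i,j)=l_{\Lambda^\circledast}$.

Next we claim that
$$[E_\eta](\Delta P^\flat_\Gamma)=t^{\binom m2}\delta_{\Gamma\Lambda}.\tag{17}$$
The construction in [BDLM2, §4.1] says that
$$P^\flat_\Gamma=(-1)^{\binom m2}\,\partial^xP_{((\Gamma^a)^R;\Gamma^s)},\tag{18}$$
with the $m$-symmetric polynomial of §7 on the right. By (E3) and (E1), $\Delta P^\flat_\Gamma$ involves only the $E_\kappa$ with $\kappa$ in the $S_m\times S_{N-m}$-orbit of $(\Gamma^a,\Gamma^s)$. This proves (17) for $\Gamma\ne\Lambda$.

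For $\Gamma=\Lambda$, (E1) shows that the left side of (17) is the coefficient of $x^\eta$. Write $P_\Lambda=m_\Lambda+\sum_{\Sigma<\Lambda}c_\Sigma m_\Sigma$. The monomial $x^\eta$ occurs in $\Delta m^\flat_\Sigma$ only if $\Sigma^s=\Lambda^s$ and $\Sigma^a$ dominates $\Lambda^a$, which is impossible for $\Sigma<\Lambda$. Its coefficient in $\Delta m^\flat_\Lambda$ is $t^{\binom m2}$. This proves (17).

Combining (15), (16) and (17),
$$K_{\Omega\Lambda}(q,t)\doteq d^{\mathbf m}_\eta\,[E_\eta]\bigl(\Delta\,\mathfrak S^q_{w_\Omega}\bigr).$$
By Theorem C this lies in $\mathbb N[q^{\pm1},t^{\pm1}]$.

Finally, $P_\Lambda$ has coefficients in $\mathcal O$, by (13) and (18). The $p_\Omega$ and the $s_\Omega$ are bases over $\mathbb Q$, so $K_{\Omega\Lambda}\in\mathcal O$. Therefore $K_{\Omega\Lambda}\in\mathbb N[q,t]$, and Theorem A is proved. ∎

The proof also shows that $K_{\Omega\Lambda}(1,1)$ is the number of reduced words of $w_\Omega$.
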